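\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\HH{\mathbb{H}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\piLip}{\pi^{\textup{Lip}}}
\newcommand{\dil}{\textup{dil}}
\newcommand{\Lip}{\textup{Lip}}
\newcommand{\Hopf}{\textup{Hopf}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\Id}{\textup{Id}}
\newcommand{\lsim}{\lesssim}

\title{Quantitative nullhomotopy beyond the Hopf invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which maps $G: S^m \to S^n$, $m>n\ge 2$, have null-homotopies in $\RR^{n+1}$ with bounded Lipschitz constant and arbitrarily small $(n+1)$-dilation. They are exactly the maps that become null-homotopic in $\Sigma K(\ZZ,n-1)$, and these even have $C^1$ null-homotopies of rank at most $n$. For every other map, the least $(n+1)$-dilation of an $L$-Lipschitz null-homotopy has order $L^{n-m}$. For maps with nonzero Hopf invariant we also find the sharp relation between the $n$-dilation and the $(n+1)$-dilation, improving a theorem of Kumanduri. As an application, the Lipschitz homotopy groups $\piLip_m(\HH^2)$ are non-trivial for all $m\ge 2$.
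\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The $k$-dilation $\dil_k(F)$ bounds the factor by which a map $F$ can increase $k$-dimensional volume. Let $G:S^m\to S^n$ be a smooth map and $i:S^n\to\RR^k$ a smooth embedding. Throughout, $m>n\ge2$, and a null-homotopy of $i\circ G$ means an extension $F:B^{m+1}\to\RR^k$ to the closed unit ball. We ask how small $\dil_{n+1}(F)$ can be when a lower dilation of $F$ is bounded.

The extreme case $\dil_{n+1}(F)=0$ is the problem of finding extensions of rank at most $n$. Building on an example of Kaufman \cite{K}, Wenger-Young \cite{WY} found Lipschitz extensions of this kind when all Hopf-Hilton invariants of $G$ vanish, and in particular when $m<2n-1$. Goldstein-Haj{\l}asz-Pankka \cite{GHP} gave a $C^1$ version. In the other direction, Haj{\l}asz-Schikorra-Tyson \cite{HST} proved that there is no such extension when $m=2n-1$ and the Hopf invariant $\Hopf(G)$ is nonzero. To our knowledge, no obstruction was known for any torsion class.

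One reason to look for obstructions is that they produce non-trivial elements in the Lipschitz homotopy groups $\piLip_m(\HH^n)$ of the Heisenberg group, which were defined in \cite{DHLT}. For $m>n$ these groups were known to be non-trivial when $m=2n-1$ with $n$ even \cite{HST} and when $m=n+1$ \cite{H}. See \cite{HMS} for a H\"older version of the first result.

Kumanduri \cite{Ku} made the Hopf invariant obstruction quantitative. He proved that if $\Hopf(G)\ne0$, then every smooth null-homotopy with $\dil_n(F)\le C$ has $\dil_{n+1}(F)\ge c(C,G,i)>0$. His proof gives $c$ of order $C^{-1}$ for large $C$. He also raised the problem of obtaining a lower bound for the integral
\[ J(F)=\int_{B^{m+1}}\dil_{n+1}(F)(x)\,dx\ \le\ \Vol(B^{m+1})\,\dil_{n+1}(F), \]
where $\dil_{n+1}(F)(x)$ is the dilation of the derivative at $x$.

Our main result identifies all the classes that are obstructed under a Lipschitz bound. The inclusion $S^{n-1}\subset K(\ZZ,n-1)$ of the bottom cell of the Eilenberg-MacLane space suspends to an inclusion $S^n\subset\Sigma K(\ZZ,n-1)$. Call $G$ \emph{rigid} if the composition
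\[ S^m\xrightarrow{\ G\ }S^n\subset\Sigma K(\ZZ,n-1) \]
is not null-homotopic.

\begin{theorem}\label{thm:main}
Let $G:S^m\to S^n$ be a smooth map, $m>n\ge2$, and let $i:S^n\to\RR^k$ be a smooth embedding.
\begin{enumerate}
\item If $G$ is rigid, then every Lipschitz null-homotopy $F$ of $i\circ G$ satisfies
\[ J(F)\ge c\,\Lip(F)^{n-m},\qquad c=c(m,n,i)>0. \]
\item If $G$ is not rigid, then $i\circ G$ has a $C^1$ null-homotopy of rank at most $n$ everywhere. It also has smooth null-homotopies with uniformly bounded Lipschitz constants and arbitrarily small $(n+1)$-dilation.
\end{enumerate}
\end{theorem}

In particular, $G$ has a Lipschitz extension of rank at most $n$ almost everywhere if and only if it is not rigid. Both parts give new cases, as we check in Proposition \ref{prop:examples}. Since $\Sigma K(\ZZ,1)=S^2$, every nonzero class in $\pi_m(S^2)$ is rigid. There is also a rigid class in $\pi_{10}(S^4)$. On the other hand, for $m\le 3n-3$ the only rigid classes are those with $m=2n-1$ and nonzero Hopf invariant. For instance, a generator of $\pi_6(S^3)$ has an extension of rank at most $3$, although it has a nonzero Hopf-Hilton invariant.

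\begin{corollary}\label{cor:heis}
If $\phi:S^n\to\HH^n$ is a bi-Lipschitz embedding and $G$ is rigid, then $\phi\circ G$ is nonzero in $\piLip_m(\HH^n)$. Hence $\pi_m(S^2)$ injects into $\piLip_m(\HH^2)$, the group $\piLip_m(\HH^2)$ is non-trivial for every $m\ge2$, and $\piLip_{10}(\HH^4)$ is non-trivial.
\end{corollary}

For the Hopf invariant a bound on the $n$-dilation is enough, as in \cite{Ku}. In that setting we prove the following inequality.

\begin{theorem}\label{thm:hopf}
Let $G:S^{2n-1}\to S^n$ be smooth. Every smooth null-homotopy $F$ of $i\circ G$ satisfies
\[ |\Hopf(G)|\le C(n,i)\,\dil_n(F)\,J(F)^{\frac{n}{n-1}}. \]
\end{theorem}

This raises Kumanduri's lower bound from $C^{-1}$ to $C^{-(n-1)/n}$, and it bounds the integral as well as the supremum. The next theorem shows that the exponents in both of our lower bounds are optimal, even for the supremum, since $\dil_n(F)\le\Lip(F)^n$.

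\begin{theorem}\label{thm:sharp}
For every smooth $G:S^m\to S^n$ and every $L\ge1$, the map $i\circ G$ has a smooth null-homotopy $F$ with
\[ \Lip(F)\le C(G,i)\,L,\qquad \dil_{n+1}(F)\le C(G,i)\,L^{n-m}. \]
\end{theorem}

Null-homotopies with small $(n+1)$-dilation were constructed in \cite{Ku} for $n>m/2$, without a Lipschitz estimate. Our construction is the suspension method of Guth \cite[Section 3]{Gu}, adapted to a fixed boundary map.

Finally, the Lipschitz bound in Theorem \ref{thm:main}(1) cannot in general be weakened to a bound on the $n$-dilation.

\begin{theorem}\label{thm:example}
Let $G:S^6\to S^2$ be a smooth map whose homotopy class has order $3$. Then $G$ is rigid, but $i\circ G$ has smooth null-homotopies with uniformly bounded $2$-dilation and arbitrarily small $3$-dilation.
\end{theorem}

We do not determine which torsion classes, if any, remain obstructed when only the $n$-dilation is bounded.

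The obstruction in Theorem \ref{thm:main} uses a randomly translated grid, as in the Federer-Fleming deformation theorem, together with a classical fibration of Ganea \cite{Ga}. The converse rests on the self-similar construction of \cite{K,WY,GHP}. That construction needs an additivity property that $G$ may not have, so we apply it to the homotopy groups of a space that classifies all low-rank maps. The better exponent in Theorem \ref{thm:hopf} comes from applying the nonlinear isoperimetric inequality to the fibers of $F$, where \cite{Ku} uses a linear inequality for forms.

\section{Preliminaries}\label{sec:background}

\subsection{$k$-dilation}
If a Lipschitz map $F$ is differentiable at $x$, then $\dil_j(F)(x)$ is the product of the $j$ largest singular values of $DF_x$. Its essential supremum is $\dil_j(F)$. It is submultiplicative under composition, it is at most $\Lip(F)^j$, and $|F^*\omega|(x)\le\dil_j(F)(x)\|\omega\|_{L^\infty}$ for every $j$-form $\omega$; see \cite[Section 2]{Gu}.

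The maps $i$ and $i^{-1}$ extend to compactly supported smooth maps $\RR^{n+1}\to\RR^k$ and $\RR^k\to\RR^{n+1}$. Composing with either one increases pointwise dilations by at most a constant factor. So from now on $i$ is the inclusion $S^n\subset\RR^{n+1}$. We write points of $\RR^{n+1}$ as $y=(y_0,\dots,y_n)$, and we let $U_\pm$ be the open ball of radius $\frac14$ about $(\pm\frac12,0,\dots,0)$.

\subsection{Rigid maps}
Write $K_j$ for a $K(\ZZ,j)$ obtained from $S^j$ by attaching cells of dimension at least $j+2$. Let $K=K_n$, and let $\iota_1,\iota_2\in\pi_n(K\vee K)$ be the two bottom cells. The following criterion comes from a standard description of $\Sigma\Omega K$; compare \cite{Ga}.

\begin{prop}\label{prop:wedge}
$G$ is rigid if and only if $(\iota_1+\iota_2)\circ G\ne0$ in $\pi_m(K\vee K)$.
\end{prop}

\begin{proof}
We may replace $K_{n-1}$ by $\Omega K$. Let $E$ be the space of paths in $K$ with at least one endpoint at the basepoint. Taking endpoints is a fibration $E\to K\vee K$ with fiber $\Omega K$. It is injective on $\pi_m$, because $\pi_m(\Omega K)=0$.

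The space $E$ is the union of two contractible path spaces that meet in $\Omega K$. Define $\Sigma\Omega K\to E$ by sending $(\gamma,t)$ to $\gamma|_{[0,2t]}$ for $t\le\frac12$ and to $\gamma|_{[2t-1,1]}$ for $t\ge\frac12$, reparametrized linearly. This map is the identity on $\Omega K$ and sends the two cones to the two path spaces, so it is a homotopy equivalence. The composition $S^n\to\Sigma\Omega K\to E\to K\vee K$ wraps one hemisphere around each bottom cell, so it is $\iota_1+\iota_2$.
\end{proof}

\begin{prop}\label{prop:examples}
\leavevmode
\begin{enumerate}
\item Every nonzero class in $\pi_m(S^2)$ is rigid.
\item If $m\le 3n-3$, then $G$ is rigid if and only if $m=2n-1$ and $\Hopf(G)\neq0$.
\item If $\nu:S^7\to S^4$ is the Hopf fibration, then $\nu\circ\Sigma^3\nu:S^{10}\to S^4$ is rigid.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because $K_1=S^1$. For the rest, recall that the homotopy fiber of $K\vee K\to K\times K$ is $Q=\Sigma(K_{n-1}\wedge K_{n-1})$, and that its bottom cell $S^{2n-1}$ maps to the Whitehead product $\pm[\iota_1,\iota_2]$ \cite{Ga}. Thus $\pi_m(Q)\cong\pi_m(K\vee K)$ for $m>n$.

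Suppose $m\le3n-3$. Since $\iota_1\circ G=\iota_2\circ G=0$, Hilton's formula \cite[XI.8]{Wh} gives
\[ (\iota_1+\iota_2)\circ G=[\iota_1,\iota_2]\circ H(G),\qquad H(G)\in\pi_m(S^{2n-1}). \]
If $m<2n-1$, then $H(G)=0$. If $m=2n-1$, then $H(G)$ has degree $\pm\Hopf(G)$, and the bottom cell generates $\pi_{2n-1}(Q)=\ZZ$. If $2n\le m\le 3n-3$, then Freudenthal's theorem gives $H(G)=\Sigma^nh$ with $h\in\pi_{m-n}(S^{n-1})$. As $m-n>n-1$, the map $h$ is null-homotopic in $K_{n-1}$, and so $\Sigma^nh$ is null-homotopic in $\Sigma(K_{n-1}\wedge S^{n-1})\subset Q$. This proves (2).

For (3), the same formula gives $(\iota_1+\iota_2)\circ\nu=\pm[\iota_1,\iota_2]$. So if $\nu\circ\Sigma^3\nu$ were not rigid, the bottom cell of $Q$ would extend to a map $S^7\cup_{\Sigma^3\nu}e^{11}\to Q$. Let $x,x'$ be the mod $2$ fundamental classes of the two copies of $K_3$. They are killed by $Sq^1$, by $Sq^4$ and by $Sq^2Sq^2=Sq^3Sq^1$. The Cartan formula gives
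\[ Sq^4(xx')=Sq^2x\cdot Sq^2x'=Sq^2(Sq^2x\cdot x'). \]
The two-cell complex has $H^9=0$, so $Sq^4$ would vanish on its class of degree $7$. This contradicts $\Hopf(\nu)=\pm1$.
\end{proof}

\subsection{A classifying space for low-rank maps}
Let $\cF$ be a sheaf of sets on the category of smooth manifolds without boundary and smooth maps. Two elements $f_0,f_1\in\cF(X)$ are \emph{concordant} if some element of $\cF(X\times\RR)$ agrees with the pullback of $f_0$ near $X\times(-\infty,0]$ and with that of $f_1$ near $X\times[1,\infty)$. We use the following theorem of Madsen-Weiss \cite[Appendix A]{MW}; see also \cite[Theorem 1.1]{BBP}.

\begin{theorem}\label{thm:MW}
There is a CW complex $|\cF|$, functorial in $\cF$, and a bijection between concordance classes in $\cF(X)$ and homotopy classes of maps $X\to|\cF|$, natural in $X$ and $\cF$.
\end{theorem}

Call a map $X\to\RR^{n+1}$ \emph{low-rank} if it is $C^1$ and its derivative has rank at most $n$ everywhere. These maps form a sheaf $\cF$. Put $Y=|\cF|$, and write $[f]$ for the homotopy class of maps to $Y$ that corresponds to a low-rank map $f$. Composition with a smooth map $\sigma:\RR^{n+1}\to\RR^{n+1}$ induces a map $\sigma_*:Y\to Y$.

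If $f$ has rank at most $1$, then $(x,t)\mapsto tf(x)$ has rank at most $2\le n$, so $f$ is concordant to $0$. Hence $Y$ is connected and simply connected, and we may identify $\pi_d(Y)$ with the set of concordance classes of low-rank maps on $S^d$. Addition has its usual description.

\begin{lemma}\label{lem:add}
Let $u$ be a low-rank map on $S^d$, $d\geq 2$, equal to a constant $z$ near the boundary of a round disk. Let $u_1$ equal $u$ on the disk and $z$ outside it, and let $u_2$ equal $z$ on the disk and $u$ outside it. Then $[u]=[u_1]+[u_2]$.
\end{lemma}

\begin{proof}
We may assume that the disk is the hemisphere centered at a unit vector $p$. On $\RR^{d+1}\setminus\{p,-p\}$ put
\[ v(x)=u_1\Big(\frac{x-p}{|x-p|}\Big)+u_2\Big(\frac{x+p}{|x+p|}\Big)-z. \]
Near each point one of the first two terms equals $z$, so $v$ is low-rank. On small spheres about $p$ and $-p$ it restricts to $u_1$ and $u_2$. Sliding $\pm p$ to the origin gives a concordance from its restriction to the sphere of radius $2$ to $u$. In $\pi_d(\RR^{d+1}\setminus\{p,-p\})$ the large sphere is the sum of the small ones, so the lemma follows by naturality.
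\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The obstruction}
We cut the domain into cubes whose images are too small to meet both $U_+$ and $U_-$. If $J(F)$ is small, the image of the $(n+1)$-skeleton misses a point in each ball. Winding around these points defines two maps to $K$, and on each cube one of them is constant.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $L=\Lip(F)$. Extend $F$ to $\RR^{m+1}$ by $F(x)=G(x/|x|)$ for $|x|\ge1$. The extension is $L$-Lipschitz and has rank at most $n$ outside the ball. Put $\delta=(4L\sqrt{m+1})^{-1}$, so that the image of a cube of side $\delta$ has diameter at most $\frac14$. It suffices to show that $G$ is not rigid if
\begin{equation}\label{eq:small}
\binom{m+1}{n+1}\delta^{n-m}J(F)<\Vol(U_+).
\end{equation}

For $v\in[0,\delta]^{m+1}$, let $X_v$ be the $(n+1)$-skeleton of the cubical grid with vertices $v+\delta\ZZ^{m+1}$. By Fubini's theorem, the left side of \eqref{eq:small} is the average over $v$ of $\int_{X_v}\dil_{n+1}(F)(x)$. Moreover, for almost every $v$ the map $F$ is differentiable at almost every point of $X_v$. By the area formula we can therefore fix $v$ with $\Vol(F(X_v))<\Vol(U_\pm)$, and choose points $p_\pm\in U_\pm\setminus F(X_v)$.

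Let $q_\pm:S^n\to S^n$ be a map of degree one that collapses the hemisphere $\{\pm y_0\le0\}$ to the basepoint. Define
\[ r_\pm:\RR^{n+1}\setminus\{p_\pm\}\to S^n\subset K,\qquad r_\pm(y)=q_\pm\Big(\frac{y-p_\pm}{|y-p_\pm|}\Big). \]
Then $r_\pm$ sends the half-space $\{\pm y_0\le\frac14\}$ to the basepoint and has degree one on the unit sphere. So $(r_+,r_-)$ maps $S^n$ into $K\vee K\subset K\times K$ and represents $\iota_1+\iota_2$.

Let $A_\pm$ be the union of the closed cells of the grid whose images miss $p_\pm$. This subcomplex contains $X_v$, and $\pi_j(K)=0$ for $j\ge n+1$. Hence $r_\pm\circ F:A_\pm\to K$ extends to a continuous map $g_\pm:\RR^{m+1}\to K$.

The image under $F$ of each closed cube lies in $\{y_0\le\frac14\}$ or in $\{-y_0\le\frac14\}$. In the first case the cube lies in $A_+$ and $g_+$ sends it to the basepoint. In the second case the same holds for $g_-$. Thus $(g_+,g_-)$ maps all of $\RR^{m+1}$ into $K\vee K$. On a large sphere it equals $(r_+,r_-)\circ G(x/|x|)$. So $(\iota_1+\iota_2)\circ G=0$, and $G$ is not rigid by Proposition \ref{prop:wedge}.
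\end{proof}

The passage to the Heisenberg group follows \cite{HST}.

\begin{proof}[Proof of Corollary \ref{cor:heis}]
Suppose $\phi\circ G$ has a Lipschitz extension $\Phi:B^{m+1}\to\HH^n$. Extend $\phi^{-1}$ to a Lipschitz map $\psi:\HH^n\to\RR^{n+1}$, and let $F=\psi\circ\Phi$. Every Lipschitz image in $\HH^n$ of a subset of $\RR^{n+1}$ has zero $(n+1)$-dimensional Hausdorff measure \cite{AK,M}. So $F$ maps every $(n+1)$-dimensional slice of the ball to a null set. By the area formula and Fubini's theorem, all $(n+1)$-minors of $DF$ vanish almost everywhere. This contradicts Theorem \ref{thm:main}(1).

Bi-Lipschitz embeddings $S^n\to\HH^n$ exist and $\piLip_2(\HH^2)\ne0$ by \cite{DHLT}. Also $\pi_m(S^2)\neq0$ for all $m\ge2$ by \cite{IMW}. The remaining claims now follow from Proposition \ref{prop:examples}.
\end{proof}

\subsection{The construction}\label{subsec:construction}
The boundary of a cube in $\RR^{n+1}$ defines a class in $\pi_n(Y)$. Our goal is to extend it over $\Sigma K_{n-1}$. We will do this by studying the operator on $\pi_*(Y)$ that replaces a map by the sum of many small copies of itself.

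Choose $N$ so large that the open unit ball of $\RR^{n+2}$ contains $M+1$ disjoint closed balls of radius $2/N$, where $M=N^{n+1}$. The same is then true in $\RR^\ell$ for every $\ell\ge n+2$. Call these balls $B_0,\dots,B_M$, with centers $x_j$, and put
\[ s_j(x)=x_j+\tfrac2Nx,\qquad D=B^\ell\setminus\bigcup_{j=1}^M\operatorname{int}B_j. \]
Thus $s_j(B^\ell)=B_j$ and $B_0\subset D$. Divide $I=[-1,1]^{n+1}$ into $M$ equal cubes with centers $c_1,\dots,c_M$, and put $\sigma_j(y)=c_j+y/N$. Define
\[ T=\sum_{j=1}^M(\sigma_j)_*:\pi_d(Y)\to\pi_d(Y). \]

The first lemma is the iteration of \cite{K,WY,GHP}, phrased as a fixed point argument.

\begin{lemma}\label{lem:iterate}
Let $\ell\ge n+2$. Let $f$ and $h$ be low-rank maps on $S^{\ell-1}$ and $D$. Suppose that $h(x)=f(x/|x|)$ near $S^{\ell-1}$, and that $h(x)=\sigma_jf\big(\frac{x-x_j}{|x-x_j|}\big)$ near $\partial B_j$ for $1\le j\le M$. Then $h$ extends to a low-rank map $u$ on $B^\ell$ with $u\circ s_j=\sigma_j\circ u$ for $1\le j\le M$.
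\end{lemma}

\begin{proof}
The $C^1$ extensions of $h$ to $B^\ell$, of any rank, form a nonempty complete metric space with distance $\sup|Du-Du'|$. For such an extension $u$, let $\Theta u$ equal $h$ on $D$ and $\sigma_j\circ u\circ s_j^{-1}$ on $B_j$, $1\le j\le M$. Near $\partial B_j$ it is given by the same formula on both sides, so it is again a $C^1$ extension. The operator $\Theta$ multiplies distances by $\frac1N\cdot\frac N2=\frac12$, so it has a fixed point $u$. Since $h$ is low-rank, $\dil_{n+1}(u)=\dil_{n+1}(\Theta u)=2^{-n-1}\dil_{n+1}(u)$. Hence $\dil_{n+1}(u)=0$.
\end{proof}

\begin{lemma}\label{lem:invert}
The endomorphism $1-T$ of $\pi_d(Y)$ is injective for $d\ge n+1$ and surjective for $d\ge n+2$.
\end{lemma}

\begin{proof}
Let $d\ge n+1$ and suppose $T[f]=[f]$. Take $\ell=d+1$. The manifold $V=\RR^\ell\setminus\{x_1,\dots,x_M\}$ is homotopy equivalent to the wedge of the spheres $\partial B_1,\dots,\partial B_M$, and the unit sphere is their sum in $\pi_d(V)$. So there is a map $V\to Y$ that represents $[\sigma_jf]$ on $\partial B_j$, and it represents $T[f]=[f]$ on the unit sphere. By Theorem \ref{thm:MW} it comes from a low-rank map on $V$, whose restrictions to these spheres are concordant to $\sigma_jf$ and $f$. Precompose with a smooth map $D\to D$ that projects a collar of each boundary sphere radially onto that sphere, and insert the concordances in the collars. This gives a map $h$ as in Lemma \ref{lem:iterate}. So $f$ has a low-rank extension to the ball, and $[f]=0$.

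Now let $d\ge n+2$ and $b\in\pi_d(Y)$. Take $\ell=d$ and regard $S^d$ as $\RR^d\cup\{\infty\}$. After precomposing with a smooth map of degree one, we can represent $b$ by a low-rank map $h_0$ that equals a constant $c_0$ outside a compact subset of $\operatorname{int}B_0$. Choose smooth functions $\varphi_0,\dots,\varphi_M$ with disjoint supports in the open unit ball, with $\varphi_j=1$ near $B_j$. The map $w=\sum_{j=0}^M\varphi_jc_j$ has rank at most $1$, so $[w]=0$.

Let $h$ equal $h_0$ on $B_0$ and $w$ on the rest of $D$. Since $\sigma_j(0)=c_j$, Lemma \ref{lem:iterate} applies with $f=0$. Extend the resulting map $u$ by zero to $S^d$. Applying Lemma \ref{lem:add} to $B_0,\dots,B_M$ in turn gives
\[ [u]=[w]+[h_0]+\sum_{j=1}^M[\sigma_j\circ u\circ s_j^{-1}]=b+T[u]. \qedhere \]
\end{proof}

To work smoothly with the boundary of a cube, we use a device from \cite{GHP}. Extend the subdivision of $I$ to a grid on $\RR^{n+1}$. Let $\lambda:\RR\to\RR$ be smooth and nondecreasing, with constant value $t$ near each $t\in-1+\frac2N\ZZ$. Put
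\[ \kappa(y)=(\lambda(y_0),\dots,\lambda(y_n)). \]
Then $\kappa$ maps a neighborhood of each closed cell of the grid into that cell. Applying $\kappa$ to a smooth approximation of the radial projection, we obtain a smooth map $e:S^n\to\RR^{n+1}$ that has image in $\partial I$ and has degree one there. It is low-rank, since its image has no interior.

\begin{lemma}\label{lem:fixed}
$T[e]=[e]$ in $\pi_n(Y)$.
\end{lemma}

\begin{proof}
Let $W$ be the $n$-skeleton of the subdivided cube $I$. It has an open neighborhood $V$ with $\kappa(V)\subset W$, so $\kappa|_V$ is low-rank and defines a map $V\to Y$. A smooth map $g:S^n\to W$ is concordant to $\kappa\circ g$, because the straight-line homotopy stays in $W$. Hence $[g]$ is the image of $g$ under the homomorphism $\pi_n(W)\to\pi_n(V)\to\pi_n(Y)$. Finally, $e=\sum_j\sigma_j\circ e$ in $\pi_n(W)\cong H_n(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
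Deform each $(\sigma_j)_*:Y\to Y$ to a based map. Let $\tau:\Omega Y\to\Omega Y$ send a loop to the concatenation of its $M$ images. Then $\tau$ induces $T$ on $\pi_d(\Omega Y)=\pi_{d+1}(Y)$. Let $Z$ be the space of pairs consisting of a point $\gamma\in\Omega Y$ and a path in $\Omega Y$ from $\gamma$ to $\tau\gamma$. The projection $Z\to\Omega Y$ is the pullback of the free path fibration of $\Omega Y$ along $(\Id,\tau)$. Its fiber is $\Omega^2Y$, and for $d\ge1$ its exact sequence reads, up to sign,
\[ \pi_{d+2}(Y)\xrightarrow{1-T}\pi_{d+2}(Y)\to\pi_d(Z)\to\pi_{d+1}(Y)\xrightarrow{1-T}\pi_{d+1}(Y). \]
By Lemma \ref{lem:fixed}, the class $[e]$ lifts to a map $S^{n-1}\to Z$. By Lemma \ref{lem:invert}, $\pi_d(Z)=0$ for all $d\ge n$. The remaining cells of $K_{n-1}$ have dimension at least $n+1$, so the lift extends to $K_{n-1}$. The adjoint of the composition $K_{n-1}\to Z\to\Omega Y$ is a map $\Sigma K_{n-1}\to Y$ that restricts to $[e]$ on $S^n$.

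If $G$ is not rigid, it follows that $[e\circ G]=[e]\circ G=0$. So $e\circ G$ is concordant to a constant, and there is a low-rank map $u$ on $B^{m+1}$ equal to $e(G(x/|x|))$ near the boundary. Let $P:\RR^{n+1}\to\RR^{n+1}$ be smooth with $P(y)=y/|y|$ for $|y|\ge1$. The boundary map $P\circ e\circ G$ of $P\circ u$ is smoothly homotopic to $G$ within $S^n$. Inserting this homotopy in a collar gives a low-rank extension $F$ of $G$ that is smooth near the boundary.

Mollifying $F$ away from the boundary gives smooth extensions of $G$ that converge to $F$ in $C^1$. Their Lipschitz constants are bounded, and their $(n+1)$-dilations tend to zero.
\end{proof}

\section{Proof of Theorem \ref{thm:hopf}}\label{sec:hopf}

As in \cite{HST,Ku}, we pull back $n$-forms by $F$ and estimate how far they are from being closed. We use two forms with disjoint supports, so that their product vanishes. We correct them to closed forms by filling small fibers of $F$, and we mollify at the length scale of those fibers.

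In this section, $A\lsim B$ means $A\le C(n)B$. A subscript $\delta$ denotes convolution on $\RR^{2n}$ with a standard mollifier supported in the ball of radius $\delta$.

\begin{lemma}\label{lem:mollify}
Let $A,B$ be bounded smooth $n$-forms on $\RR^{2n}$ with $dA,dB$ integrable. Suppose that for each $R$, the $R$-neighborhoods of their supports have bounded intersection. Then
\[ \Big|\int A_\delta\wedge B_\delta-\int A\wedge B\Big|\lsim\delta\big(\|A\|_{L^\infty}\|dB\|_{L^1}+\|dA\|_{L^1}\|B\|_{L^\infty}\big). \]
\end{lemma}

\begin{proof}
Let $B^v(x)=B(x+v)$ and $\varphi(v)=\int A\wedge B^v$. By Cartan's formula and Stokes' theorem,
\[ \frac{d}{dt}\varphi(tv)=\int A\wedge(i_v\,dB^{tv}+d\,i_vB^{tv})=\int A\wedge i_v\,dB^{tv}\pm\int dA\wedge i_vB^{tv}. \]
There is no boundary term, because all the products have compact support. So $|\varphi(v)-\varphi(0)|$ obeys the stated bound for $|v|\le2\delta$, and $\int A_\delta\wedge B_\delta$ is an average of these values $\varphi(v)$.
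\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Let $\Lambda=\dil_n(F)$, let $J$ be any number greater than $J(F)$, and put $V=J^{n/(n-1)}$. Precompose $F$ with a smooth $1$-Lipschitz radial map $\RR^{2n}\to B^{2n}$ that is the identity for $|x|\le1-\eta$ and equals $x/|x|$ for $|x|\ge1+\eta$. Taking $\eta$ small, we may assume that $F$ is smooth on $\RR^{2n}$, equals $G(x/|x|)$ for $|x|\ge2$, and satisfies $\dil_n(F)\le\Lambda$ and $\int\dil_{n+1}(F)(x)\,dx<J$.

By the coarea formula, $\int\Vol_{n-1}(F^{-1}(y))\,dy<J$. Let $O_\pm$ be the set of regular values $y\in U_\pm$ with $\Vol_{n-1}(F^{-1}(y))<2J/\Vol(U_\pm)$. This set is open, since $F$ is proper over $U_\pm$. By Sard's theorem and Markov's inequality, it has at least half the measure of $U_\pm$. Choose smooth functions $\rho_\pm$ with compact support in $O_\pm$ such that $0\le\rho_\pm\lsim1$ and $\int\rho_\pm=1$. Put
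\[ \omega_\pm=\Big(\int_{\mp\infty}^{y_0}\rho_\pm(t,y_1,\dots,y_n)\,dt\Big)dy_1\wedge\dots\wedge dy_n,\qquad a^\pm=F^*\omega_\pm. \]
Then $d\omega_\pm=\rho_\pm\,dy_0\wedge\dots\wedge dy_n$, so $\int_{S^n}\omega_\pm=1$. Also $|\omega_\pm|\lsim1$, and $\omega_\pm$ is supported in $\{\pm y_0\ge\frac14\}$. Hence $da^\pm$ has compact support, and
\[ a^+\wedge a^-=0,\qquad\|a^\pm\|_{L^\infty}\lsim\Lambda,\qquad\|da^\pm\|_{L^1}\lsim J. \]
For $|x|\ge2$ the supports of $a^\pm$ lie in cones over disjoint compact subsets of $S^{2n-1}$. So Lemma \ref{lem:mollify} applies and gives
\begin{equation}\label{eq:product}
\Big|\int a^+_\delta\wedge a^-_\delta\Big|\lsim\delta\Lambda J.
\end{equation}

Next we find small primitives of $da^\pm$. For $y\in O_\pm$, the fiber $F^{-1}(y)$ is a closed oriented $(n-1)$-manifold of volume $\lsim J$ in the ball $\{|x|\le2\}$. By the isoperimetric inequality \cite[4.2.10]{Fe}, it bounds an integral current of mass $\lsim V$, which we may project into that ball. So for each smooth $(n-1)$-form $\theta$,
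\[ \Big|\int da^\pm\wedge\theta\Big|=\Big|\int\rho_\pm(y)\Big(\int_{F^{-1}(y)}\theta\Big)dy\Big|\lsim V\sup_{|x|\le2}|d\theta|. \]
By the Hahn-Banach and Riesz theorems, there are compactly supported $n$-forms $\mu^\pm$, with measure coefficients of total mass $\lsim V$, such that $d\mu^\pm=da^\pm$. Their mollifications satisfy
\begin{equation}\label{eq:primitive}
\|\mu_\delta^\pm\|_{L^1}\lsim V,\qquad\|\mu_\delta^\pm\|_{L^\infty}\lsim V\delta^{-2n}.
\end{equation}

We claim that for every $\delta>0$,
\begin{equation}\label{eq:hopf}
\Hopf(G)=\int(a^+_\delta-\mu^+_\delta)\wedge(a^-_\delta-\mu^-_\delta).
\end{equation}
Since $n\ge2$, the compactly supported cohomology of $\RR^{2n}$ vanishes in degrees $n$ and $n+1$. Choose compactly supported smooth forms $\alpha^\pm$ with $d\alpha^\pm=da^\pm$. The forms $A^\pm=a^\pm-\alpha^\pm$ are closed, so $A^+=d\xi$ for some $\xi$. By Stokes' theorem, $\int A^+\wedge A^-$ is the integral of $\xi\wedge a^-$ over a large sphere, on which $d\xi=G^*\omega_+$ and $a^-=G^*\omega_-$. This is Whitehead's formula for $\Hopf(G)$ \cite[\S17]{BT}. Using two different forms does not affect it: on $S^n$ we have $\omega_--\omega_+=d\zeta$, and $\int\xi\wedge G^*d\zeta=\pm\int G^*(\omega_+\wedge\zeta)=0$.

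By Lemma \ref{lem:mollify}, we also have $\int A^+_\delta\wedge A^-_\delta=\Hopf(G)$. The forms $\alpha^\pm_\delta-\mu^\pm_\delta$ are closed with compact support, so they have compactly supported primitives. Adding them to $A^\pm_\delta$ therefore leaves the integral unchanged. This proves \eqref{eq:hopf}.

Expanding \eqref{eq:hopf} and using \eqref{eq:product} and \eqref{eq:primitive}, we get
\[ |\Hopf(G)|\lsim\delta\Lambda J+\Lambda V+V^2\delta^{-2n}. \]
With $\delta=tJ^{1/(n-1)}$, this becomes $|\Hopf(G)|\le C(n)\big((t+1)\Lambda V+t^{-2n}\big)$. Fix $t=t(n)$ so that $C(n)t^{-2n}\le\frac12$. Since $\Hopf(G)$ is an integer, it follows that $|\Hopf(G)|\le2C(n)(t+1)\Lambda V$. Letting $J$ decrease to $J(F)$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

We first concentrate $G$ in a disk of radius $1/L$. Then we shrink the target sphere slowly along a tube of length $L^m$ that has this disk as its cross-section. In this section, implied constants depend only on $G$.

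\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix a diffeomorphism between $B^{m+1}$ minus a boundary point and the half-space $\RR^m\times[0,\infty)$. Represent the class of $G$ by a smooth map $g:\RR^m\to S^n$ that equals a constant $z$ for $|x|\ge\frac12$. We will build a smooth map $\Phi$ on the half-space that satisfies the required bounds, equals $g(x)$ for $t\le\frac14$, and equals $z$ outside a compact set independent of $L$. On a fixed neighborhood of $\partial B^{m+1}$, this map takes values in $S^n$ and does not depend on $L$. Altering it there by a fixed homotopy gives the theorem.

For $0\le t\le1$ put $\Phi(x,t)=g(x/s(t))$. Here $s$ is smooth and nonincreasing, with $s=1$ on $[0,\frac14]$, $s=1/L$ near $1$, and $|s'|\lsim1$. On this region $\Phi$ has rank at most $n$, and $|D\Phi|\lsim1/s\le L$.

Next take a simple edge path in the lattice $(0,1)+\frac{10}L\ZZ^{m+1}$ that starts vertically upward from $(0,1)$ and then runs back and forth through a box above height $1$. A box of fixed size holds such a path of length at least $10L^m$. Round off the corners within distance $4/L$ of the vertices, to get a smooth curve of curvature at most $L/2$. Using arclength and a parallel normal frame, we obtain an embedded tube
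\[ \Psi:\{x\in\RR^m:|x|\le1/L\}\times[0,L^m]\to\RR^m\times[1,\infty). \]
It satisfies $\Psi(x,t)=(x,1+t)$ for small $t$, and the singular values of $D\Psi$ lie in $[\frac12,\frac32]$.

Fix a smooth $\chi:[0,1]\to[0,1]$ that equals $1$ near $0$ and $0$ near $1$. Above height $1$, let $\Phi=z$ off the tube, and on the tube let
\[ \Phi(\Psi(x,t))=z+\chi(t/L^m)\big(g(Lx)-z\big). \]
Then $\Phi$ is smooth. The $x$-derivative of the right side has norm $\lsim L$ and rank at most $n$, and the $t$-derivative has norm $\lsim L^{-m}$. Every nonzero $(n+1)$-minor must involve the $t$-derivative. Hence $\Lip(\Phi)\lsim L$ and $\dil_{n+1}(\Phi)\lsim L^{n-m}$.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

We write $G$ in terms of a Whitehead product of two spheres joined by an arc, and we subdivide both spheres at once. This produces $N^6$ small copies of the configuration, which fit in $B^7$. The arcs do not shrink, so the Lipschitz constant grows, but they contribute nothing to the $2$-dilation.

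\begin{proof}[Proof of Theorem \ref{thm:example}]
The map $G$ is rigid by Proposition \ref{prop:examples}. We use $I$, $\sigma_j$, $\kappa$ and $P$ from Section \ref{subsec:construction} with $n=2$. Take $N$ so large that the open unit ball of $\RR^7$ contains $N^6$ disjoint closed balls $B_{jl}$ of radius $2/N$, where $1\le j,l\le N^3$. Let $s_{jl}:B^7\to B_{jl}$ be the homotheties, and let $D$ be the complement in $B^7$ of the interiors of the $B_{jl}$.

Let $X\subset\RR^3$ be the union of three pieces: the cube $I$, the cube $I'=I+(4,0,0)$, and the segment $A$ from $(1,1,1)$ to $(3,1,1)$. It is a subcomplex of the grid. Call a map from a manifold to $X$ \emph{tame} if it is locally a smooth map into one piece. Smooth approximation followed by $\kappa$ produces tame maps, and the straight-line homotopy from a tame map $f$ to $\kappa\circ f$ is tame. So maps from compact manifolds into a subcomplex of $X$, and homotopies between tame maps in that subcomplex, can be taken to be tame.

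Define $\sigma_{jl}:X\to X$ to be $\sigma_j$ on $I$ and the translated copy of $\sigma_l$ on $I'$. On $A$, let it be a tame path in the $1$-skeleton of $X$ joining the images of the endpoints. If $u$ is tame, then so is $\sigma_{jl}\circ u$, and
\begin{equation}\label{eq:contract}
\dil_p(\sigma_{jl}\circ u\circ s_{jl}^{-1})\le2^{-p}\,\dil_p(u),\qquad p=2,3.
\end{equation}
Indeed, where $u$ maps into a cube this is a scaling identity, and where it maps into $A$ the composition has rank at most $1$.

Let $\alpha\in\pi_6(S^3)\cong\ZZ/12$ have order $3$. The Hopf-Hilton invariants are homomorphisms from $\pi_6(S^3)$ to $\pi_6(S^5)=\ZZ/2$ and to trivial groups, so they vanish on $\alpha$. Hence $(\beta+\beta')\circ\alpha=\beta\circ\alpha+\beta'\circ\alpha$ for all classes $\beta,\beta'$ in $\pi_3$ of any space \cite[XI.8]{Wh}. Let $\iota,\iota'$ be the classes of $\partial I,\partial I'$, and let $f:S^6\to\partial I\cup A\cup\partial I'$ be a tame map representing $[\iota,\iota']\circ\alpha$. In the simply connected $2$-skeleton $X^{(2)}$ we have $\iota=\sum_j\iota_j$ and $\iota'=\sum_l\iota'_l$, where $\iota_j,\iota_l'$ are the boundaries of the small cubes. Therefore
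\[ f=\sum_{j,l}[\iota_j,\iota'_l]\circ\alpha=\sum_{j,l}\sigma_{jl}\circ f\qquad\text{in }\pi_6(X^{(2)}). \]
So there is a tame map $h:D\to X^{(2)}$ that equals $f$ on $S^6$, equals $\sigma_{jl}\circ f\circ s_{jl}^{-1}$ on $\partial B_{jl}$, and is radially constant near each of these spheres.

Since $X$ is contractible, there is a tame map $u_0:B^7\to X$ equal to $f(x/|x|)$ near the boundary. Define tame maps $u_{r+1}$ to be $h$ on $D$ and $\sigma_{jl}\circ u_r\circ s_{jl}^{-1}$ on $B_{jl}$. By \eqref{eq:contract} and $\dil_3(h)=0$,
\[ \dil_2(u_r)\le\max\big(\dil_2(h),\dil_2(u_0)\big),\qquad\dil_3(u_r)\le8^{-r}\dil_3(u_0). \]

Fold $X$ onto $I$ by collapsing $A$ and reflecting $I'$ in the plane $y_0=2$, and then apply $P$. This turns the $u_r$ into smooth maps that satisfy the same bounds up to a constant. Their common boundary map $S^6\to S^2$ represents $[\Id,-\Id]\circ\alpha=\pm2\,\eta\circ\alpha$, where $\eta:S^3\to S^2$ is the Hopf fibration. Composition with $\eta$ is an isomorphism $\pi_6(S^3)\to\pi_6(S^2)$, so one of the two choices of $\alpha$ gives the class of $G$. Adding a fixed homotopy in a collar completes the proof.
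\end{proof}

\end{document}
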